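\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\RHom}{RHom}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\Zbar}{{\overline\bbZ}}
\newcommand{\Fq}{{\bbF_q}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bT}{{\mathbf T}}
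\newcommand{\bU}{{\mathbf U}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\GF}{{\bG^F}}
\newcommand{\MF}{{\bM^F}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\Cuni}{{\mathcal C_{\mathrm{uni}}}}
\newcommand{\Creg}{{\mathcal C_{\mathrm{reg}}}}
\newcommand{\tX}{{\tilde\CX}}
\newcommand{\tphi}{{\tilde\varphi}}
\newcommand{\sgn}{\varepsilon}
\newcommand{\sR}{{}^*\!R}
\newcommand{\RG}{{\mathrm R\Gamma_c}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\inv}{^{-1}}
\newcommand{\scal}[2]{\langle\,#1,#2\,\rangle}

\begin{document}
\title[Lusztig restriction over an arbitrary finite field]
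{Lusztig restriction of unipotently supported class functions over an
arbitrary finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Fix a connected reductive group $\bG$ defined over a finite field $\Fq$ of
characteristic $p$, with Frobenius endomorphism $F$, and call $F$-stable
objects rational. Let $\bM$ be a rational Levi subgroup. In \cite{DLM3},
Digne, Lehrer and Michel computed the Lusztig restriction $\sR^\bG_\bM$ on
the space $\Cuni(\GF)$ of class functions supported on unipotent elements.
Their main theorem \cite[3.14]{DLM3} identifies it, block by block, with the
restriction of class functions between cosets of Coxeter groups. From this
they derive the Lusztig restriction of generalized Gelfand-Graev characters
\cite[6.11]{DLM3}.

They assume that $p$ is good and that $q$ is large. The bound on $q$ comes
from Lusztig's theorem \cite{GF} comparing Lusztig induction with the
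induction of character sheaves. The condition on $p$ in that theorem became
unnecessary with \cite{Cl}, and Shoji \cite{Sh} removed the condition on $q$
for groups with connected centre. For other groups, such as $\SL_n$ and
$\mathrm{Sp}_{2n}$, it has remained, and its removal is the stated motivation
of Geck's recent paper \cite{Ge2}. We show here that the main theorem of
\cite{DLM3} and Lusztig's comparison theorem hold for every $\bG$, every $p$
and every $q$ (\ref{main} and \ref{comparison}).

We then turn to Kawanaka's generalized Gelfand-Graev characters $\Gamma_u$,
which are defined when $p$ is good. For every good $p$ and every $q$ we prove
(\ref{restriction}) that
$$\sR^\bG_\bM\Gamma^\bG_u=\sgn_\bG\sgn_\bM\sum_{[v]}
q^{(\dim C_\bG(u)-\dim C_\bM(v))/2}\,g_{u,v}(q\inv)\,\Gamma^\bM_v.$$
Here $[v]$ runs over the unipotent classes of $\MF$, and the two-variable
Green function $g_{u,v}(q)$ is the value at $u$ of the Lusztig induction of
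the characteristic function of $[v]$. No roots of unity occur in this formula,
because the question about them raised in \cite[6.12]{DLM3} has a positive
answer (\ref{zeta}). That answer was known for regular blocks
\cite{DLM2,DLM3} and, under further restrictions on $p$ and $q$, from the work
of Waldspurger \cite{Wa} and Letellier \cite{Le}.

The coefficients in the formula are integers, since the $\Gamma_u$ form a
$\bbZ$-basis of the unipotently supported virtual characters
(\ref{kawanaka}). This was conjectured by Kawanaka \cite[3.3.1]{Ka1}. For
connected centre it was proved by him in type $A$ and the exceptional types
\cite{Ka2}, and by Geck and H\'ezard for large $p$ and $q$ \cite{GH}; Taylor
\cite{Ta1} extended their result to most simple groups with disconnected
centre. We also show that the natural analogue for bad $p$ is always false
(\ref{bad}).

Ordinary Gelfand-Graev characters exist for all $p$. We prove for all $p$ and
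$q$ that the Lusztig restriction of such a character is, up to sign, again one
(\ref{regular}). This was known for connected centre \cite{DLM1}, and for good
$p$ and large $q$ \cite{DLM2,Bo}. Combining it with theorems of Dudas
\cite{Du} and Eteve \cite{Et}, we obtain the same statement for complexes of
modules (\ref{derived}). That was conjectured by Bonnaf\'e and Rouquier
\cite[2.3]{BR}, and proved by Dudas when $\bM$ is a torus.

To reach small $q$ we compare $F$ with $F^n$ modulo a large prime $n$.
Congruences of this kind for Green functions go back to Hartley and Turull and
to Geck \cite{Ge1}. The restriction of scalars which we use is due to Digne
\cite{Di}. Cotner \cite{Co} used it to show that Lusztig induction commutes
with the Glauberman correspondence, and so reduced the Mackey formula to large
$q$. Geck \cite{Ge2} proposed to treat Lusztig's theorem in a similar way,
through a conjecture on the Glauberman correspondents of character sheaves.
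We neither use nor prove that conjecture. Our observation is that a congruence
at one pair of unipotent elements, valid for infinitely many $n$, is enough.
This occupies \S3. A second congruence disposes of the roots of unity in \S4.
Generalized Gelfand-Graev characters are treated in \S5, and the regular case
in \S6.

\section{Preliminaries}
We fix a prime $\ell\ne p$ and identify $\overline\bbQ_\ell$ with $\mathbb C$;
the ring of algebraic integers is $\Zbar$. For a group $\bH$ over $\Fq$ we
write $Z_\bH$ for its centre and $\sgn_\bH=(-1)^{\Fq\text{-rank of }\bH}$, and
we put $\eta_\bG=\sgn_\bG\sgn_{Z^0_\bG}$. For $u$ unipotent, let
$A(u)=C_\bG(u)/C^0_\bG(u)$ and $b_u=\frac12(\dim C_\bG(u)-\rk\bG)$. For an
element $v$ of a Levi subgroup $\bM$, the number $b_v$ is computed in $\bM$.
The duality involution is written $\cD_\bG$.

Let $\bM\bV$ be a parabolic subgroup with unipotent radical $\bV$ and rational
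Levi complement $\bM$. The group $\GF\times\MF$ acts on
$$\bX_\bV=\{x\bV\in\bG/\bV\mid x\inv F(x)\in\bV\cdot F(\bV)\}$$
by $(g,m):x\bV\mapsto gxm\inv\bV$, and $H^*_c(\bX_\bV)$ defines the adjoint
maps $R^\bG_\bM$ and $\sR^\bG_\bM$. They do not depend on $\bV$
\cite[8.7.2]{GRV}. We need this only when $q>2$ or when $F$ stabilizes no
quasi-simple component, and then it follows from the Mackey formula of
\cite{BM}. By the character formula \cite[12.2]{DM}, both maps commute with
restriction to the unipotent elements. For unipotent $u\in\GF$ we have
\begin{equation}\label{defg}
(R^\bG_\bM h)(u)=\sum_{[v]}g_{u,v}\,h(v),\qquad
g_{u,v}=\frac{\Tr((u,v)\mid H^*_c(\bX_\bV))}{|C_\MF(v)|}\in\bbQ.
\end{equation}

We recall the generalized Springer correspondence. Consider pairs
$\iota=(C_\iota,\CE_\iota)$ formed by a unipotent class and an irreducible
equivariant local system on it, and put $b_\iota=b_u$ for $u\in C_\iota$. The
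pairs fall into blocks. A rational block $\CI$ has a rational cuspidal datum
$(\bL,\iota_0)$, where $\bL$ is a Levi complement of a rational parabolic
subgroup. Its pairs correspond bijectively to the irreducible characters
$\varphi_\iota$ of $W=N_\bG(\bL)/\bL$, which is a Coxeter group with
reflection representation $Y(Z^0_\bL/Z^0_\bG)\otimes\mathbb R$. Let $\CW$ be
the coset $WF$ and $s$ the semisimple rank of $\bL$.

Choose an isomorphism $F^*\CE_{\iota_0}\simeq\CE_{\iota_0}$ of finite order on
the stalks at rational points. For $\iota\in\CI^F$ let $\tphi_\iota$ be the
preferred extension of $\varphi_\iota$ to $\CW$; it is integer valued. As in
\cite[24.2]{CS}, these choices fix Frobenius structures on $\CE_\iota$ and on
$\IC(\overline C_\iota,\CE_\iota)$, with characteristic functions $\CY_\iota$
and $\CX_\iota$. Put $\tX_\iota=q^{b_\iota}\CX_\iota$, and define a linear map
$Q^\bG$ from class functions on $\CW$ to $\Cuni(\GF)$ by
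$Q^\bG(\tphi_\iota)=\tX_\iota$. This is the map of \cite[3.1]{DLM3} divided by
the constant $q^{s/2}$. Let $\gamma_{wF}$ be $|C_W(wF)|$ times the
characteristic function of the class of $wF$, and let $\bL_w$ be the twist of
$\bL$ by $w\in W$. We put
$$Q^\bG_{wF}=Q^\bG(\gamma_{wF})=\sum_{\iota\in\CI^F}\tphi_\iota(wF)\tX_\iota,
\qquad \CZ(wF)=q^s|Z^{0F}_{\bL_w}|.$$

The following facts are due to Lusztig (\cite[\S\S8--9]{ICC},
\cite[\S\S8--10, \S24]{CS}; see also \cite[\S1]{DLM2} and
\cite[2.2, 3.6]{DLM3}). They involve no Lusztig induction and no condition on
$q$, and by \cite{Cl} they hold for all $p$.

\begin{proposition}\label{facts}\leavevmode
\begin{enumerate}
\item[(i)] Frobenius has finite order on the stalks of $\CE_\iota$ at rational
points. The $\CY_\iota$ whose support contains a given $u$, viewed as
functions on the coset $A(u)F$, form an orthonormal basis of its class
functions. The contragredient of $\CE_\iota$ gives the functions
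$\overline{\CY_\iota}$ and $\overline{\CX_\iota}$.
\item[(ii)] We have $\CX_\iota=\sum_{\kappa\in\CI^F}P_{\kappa,\iota}\CY_\kappa$
with $P_{\kappa,\iota}\in\bbZ$ and $P_{\iota,\iota}=1$. For $\kappa\ne\iota$,
$P_{\kappa,\iota}=0$ unless
$C_\kappa\subset\overline C_\iota\setminus C_\iota$.
\item[(iii)] The space $\Cuni(\GF)$ is the orthogonal sum over the rational
blocks of the images of the maps $Q^\bG$, and
$\scal{Q^\bG(\theta)}{Q^\bG(\theta')}=\scal{\CZ\inv\theta}{\theta'}_\CW$.
\item[(iv)] The closure of the class induced from $C_{\iota_0}$ contains all
the $C_\iota$ with $\iota\in\CI$. That class supports exactly one pair of
$\CI$, which corresponds to the trivial character.
\item[(v)] The function $Q^\bG_{wF}$ is the generalized Green function, defined
by induction of perverse sheaves, attached to $(\bL_w,f_w)$. Here $f_w$ is
$q^{b_{\iota_0}}$ times the characteristic function of the cuspidal pair of
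$\bL_w$, for a Frobenius structure of finite order. Signs are normalized so
that the generalized Green function of $\bL_w$ itself is $f_w$.
\item[(vi)] Suppose that $\bM$ contains a conjugate of $\bL$. Then exactly one
block $\CI_\bM$ of $\bM$ has cuspidal datum conjugate to $(\bL,\iota_0)$, and
its coset identifies with a subcoset $\CW_\bM$ of $\CW$. The choices for $\bM$
can be made so that, for $wF\in\CW_\bM$, we have $\bL_w\subset\bM$ and
$Q^\bM_{wF}$ is attached to the same $(\bL_w,f_w)$ as $Q^\bG_{wF}$.
\end{enumerate}
\end{proposition}

By (iii), the distinct $Q^\bG_{wF}$ of all the rational blocks form an
orthogonal basis of $\Cuni(\GF)$. Our starting point is \cite[1.14]{GF}, which
is likewise valid for all $p$ by \cite{Cl} (see \cite[3.4]{Ge2}).

\begin{theorem}[Lusztig]\label{large}
There is a constant $q_0$, depending only on the root datum of $\bG$, such
that $R^\bG_{\bL_w}f_w=Q^\bG_{wF}$ whenever $q>q_0$.
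\end{theorem}

\section{Generalized Green functions and extension of the base field}
A superscript $(n)$ will mark the object obtained on replacing $F$ by $F^n$
and each Frobenius structure by its $n$-th iterate. We fix a sufficiently
divisible multiple $m$ of $p$, and call $n\ge1$ {\it admissible} if
$n\equiv1\pmod m$. There are infinitely many admissible primes.

A quantity $x$ will be called {\it polynomial} if there is a Laurent
polynomial with algebraic coefficients whose value at $q^n$ is $x^{(n)}$ for
every admissible $n$. We then write $x^*$ for its value at $q\inv$.
Congruences modulo a prime $n$ are taken in $\Zbar\otimes\bbZ_{(n)}$. By
Fermat's theorem, a polynomial quantity satisfies $x^{(n)}\equiv x\pmod n$ for
almost all admissible primes $n$. An algebraic number which is congruent to
$0$ modulo infinitely many primes is $0$.

\begin{lemma}\label{poly}
For admissible $n$, the inclusion $\GF\subset\bG^{F^n}$ induces a bijection on
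unipotent classes. For unipotent $u\in\GF$, the quantities $|C_\GF(u)|$,
$\CZ(wF)$, $P_{\kappa,\iota}$, $\CX_\iota(u)$ and $Q^\bG_{wF}(u)$ are
polynomial, and $\CY^{(n)}_\iota(u)=\CY_\iota(u)$.
\end{lemma}
\begin{proof}
Take $m$ such that $F^m$ fixes every pair. Take it also to be a multiple of
the exponents of the finite groups $A(u)\rtimes\langle F\rangle$ and
$W\rtimes\langle F\rangle$, and of the orders of Frobenius on the stalks in
\ref{facts}(i). The rational class with parameter $aF\in A(u)F$ has parameter
$(aF)^n=aF$ over $\bbF_{q^n}$, which gives the bijection. The assertion on
$\CY_\iota$ is clear, and the orders of groups are polynomial by the usual
order formula.

On the unipotent variety, the induced complex is a sum of tensor products of
the irreducible representations of $W$ with the complexes
$\IC(\overline C_\iota,\CE_\iota)$, shifted and twisted, and Frobenius acts
factor by factor. Since $(wF)^n$ acts as $wF$ on the first factors, the
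iterated Frobenius structures are those prescribed in \S2 for $F^n$, and
$Q^{(n)}_{wF}=\sum_\iota\tphi_\iota(wF)\tX_\iota^{(n)}$.

It remains to treat the matrix $P$. By \ref{facts}(iii), the Gram matrix of
the $\CX^{(n)}_\iota$ is the value at $q^n$ of a fixed matrix over $\bbQ(t)$.
It is positive definite, and equals ${}^tP^{(n)}D^{(n)}P^{(n)}$, where the
Gram matrix $D^{(n)}$ of the $\CY_\iota^{(n)}$ is block diagonal and $P^{(n)}$
is block unitriangular. Gaussian elimination shows that $P^{(n)}$ is also the
value at $q^n$ of a fixed matrix over $\bbQ(t)$. Finally, an element of
$\bbQ(t)$ which is integral at infinitely many integers is a polynomial.
\end{proof}

The proof of the next lemma uses the construction of \cite[\S3]{Di} and
\cite[\S2]{Co}.

\begin{lemma}\label{cong}
Let $u\in\GF$ and $v\in\MF$ be unipotent, and let $n\ne p$ be a prime. Then
$$\Tr((u,v)\mid H^*_c(\bX^{(n)}_\bV))\equiv\Tr((u,v)\mid H^*_c(\bX_\bV))\pmod n.$$
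In particular $g^{(n)}_{u,v}\equiv g_{u,v}\pmod n$ for almost all admissible
primes $n$.
\end{lemma}
\begin{proof}
Let $\sigma(x_1,\dots,x_n)=(x_n,x_1,\dots,x_{n-1})$, and give $\bG^n$ the
Frobenius endomorphism $F'=\sigma\circ(F\times\dots\times F)$. The first
projection identifies $(\bG^n)^{F'}$ with $\bG^{F^n}$, and $u$ corresponds to
$(u,\dots,u)$; the same holds for $\bM$ and $v$. The Levi subgroup $\bM^n$ is
a complement in parabolic subgroups with unipotent radicals
$$\bV_1=\bV\times\dots\times\bV\qquad\text{and}\qquad
\bV_2=\bV\times F(\bV)\times\dots\times F^{n-1}(\bV).$$
Let $\bX_1$ and $\bX_2$ be the corresponding varieties. As $F'$ stabilizes no
quasi-simple component, they define the same Lusztig induction. Hence
$\tau=(u,v)$ has the same trace on $H_c^*(\bX_1)$ and on $H_c^*(\bX_2)$.

The equations of $\bX_2$ say that $x_{i+1}F^i(\bV)=F^i(x_1\bV)$ for $1\le i<n$
and that $x_1\inv F^n(x_1)\in\bV\cdot F^n(\bV)$. So the first projection
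identifies $\bX_2$ with $\bX^{(n)}_\bV$.

On the other hand $\sigma$ acts on $\bX_1$ and commutes with $\tau$, and its
fixed variety is the diagonal copy of $\bX_\bV$. Since $\sigma$ has order
prime to $p$ and $\tau$ has order a power of $p$, \cite[3.2]{DL} gives
$$\Tr(\sigma\tau\mid H^*_c(\bX_1))=\Tr(\tau\mid H^*_c(\bX_\bV)).$$
The traces of $\sigma\tau$ and of $\tau$ on $H^*_c(\bX_1)$ are integers
\cite[3.3]{DL}. They are congruent modulo $1-e^{2\pi i/n}$, hence modulo $n$.
The last assertion follows because $|C_\MF(v)|$ is polynomial.
\end{proof}

\begin{theorem}\label{main}
Let $p$ and $q$ be arbitrary, let $\CI$ be a rational block, and let $\bM$ be
a rational Levi subgroup of $\bG$.
\begin{enumerate}
\item[(i)] We have $R^\bG_{\bL_w}f_w=Q^\bG_{wF}$ for all $w\in W$.
\item[(ii)] If $\bM$ contains no conjugate of $\bL$, then
$\sR^\bG_\bM\circ Q^\bG=0$. Otherwise
$$R^\bG_\bM\circ Q^\bM=Q^\bG\circ\Ind^\CW_{\CW_\bM}\qquad\text{and}\qquad
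\sR^\bG_\bM\circ Q^\bG=Q^\bM\circ\Res^\CW_{\CW_\bM}.$$
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $\bM$ contains a conjugate of $\bL$. For $wF\in\CW_\bM$ and
unipotent $u\in\GF$, consider the algebraic number
$$\delta=Q^\bG_{wF}(u)-\sum_{[v]}g_{u,v}\,Q^\bM_{wF}(v).$$
By \ref{poly}, the same elements $v$ represent the unipotent classes of
$\bM^{F^n}$ for admissible $n$. So \ref{poly} and \ref{cong} give
$\delta\equiv\delta^{(n)}\pmod n$ for almost all admissible primes $n$. For
large $n$, Theorem \ref{large} applies to both $\bG$ and $\bM$ over
$\bbF_{q^n}$, and transitivity of Lusztig induction gives $\delta^{(n)}=0$.
Hence $\delta=0$, that is,
\begin{equation}\label{trans}
R^\bG_\bM Q^\bM_{wF}=Q^\bG_{wF}.
\end{equation}
The case $\bM=\bL_w$ is (i). Induction from $\CW_\bM$ to $\CW$ takes
$\gamma_{wF}$ to $\gamma_{wF}$, so \eqref{trans} is also the formula for
$R^\bG_\bM$ in (ii).

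By adjunction and \ref{facts}(iii), $\sR^\bG_\bM Q^\bG(\theta)$ is therefore
orthogonal to every block of $\bM$ other than $\CI_\bM$. In particular it
vanishes if $\bM$ contains no conjugate of $\bL$. Otherwise, for every class
function $\theta'$ on $\CW_\bM$,
\begin{align*}
\scal{\sR^\bG_\bM Q^\bG(\theta)}{Q^\bM(\theta')}
&=\scal{\CZ\inv\theta}{\Ind\theta'}_\CW\\
&=\scal{\CZ\inv\Res\theta}{\theta'}_{\CW_\bM}
=\scal{Q^\bM(\Res\theta)}{Q^\bM(\theta')},
\end{align*}
as in \cite[3.14]{DLM3}.
\end{proof}

\begin{corollary}\label{comparison}
Let $p$ and $q$ be arbitrary. Let $A$ be a cuspidal character sheaf on a
rational Levi subgroup $\bM$, with a Frobenius structure, and let $K$ be the
induced complex on $\bG$, with the induced structure. Then their
characteristic functions satisfy $\chi_K=R^\bG_\bM\chi_A$.
\end{corollary}
\begin{proof}
This is the deduction of \cite[9.2]{GF} from \cite[1.14]{GF}. Let $tu$ be a
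Jordan decomposition in $\GF$ and put $\bH=C^0_\bG(t)$. For $x\in\GF$ with
$x\inv tx\in\bM$, put $\bM_x=x\bM x\inv\cap\bH$, and let
$h_x(v)=\chi_A(x\inv tvx)$ for unipotent $v\in\bM_x^F$. By \cite[12.2]{DM},
$$(R^\bG_\bM\chi_A)(tu)=|\MF|\inv|\bH^F|\inv\sum_x|\bM_x^F|\,
(R^\bH_{\bM_x}h_x)(u).$$
Each $h_x$ is a linear combination of characteristic functions of cuspidal
pairs. By \cite[8.5]{CS}, $\chi_K(tu)$ is given by the same expression, with
the corresponding combination of generalized Green functions in place of
$R^\bH_{\bM_x}h_x$. Now apply \ref{main}(i) to $\bH$.
\end{proof}

Part (i) of the next corollary should be compared with the formulae of
\cite{DM2}.

\begin{corollary}\label{gpoly}\leavevmode
\begin{enumerate}
\item[(i)] The quantity $g_{u,v}$ is polynomial, with rational coefficients.
For $wF\in\CW_\bM$ we have
$Q^\bG_{wF}(u)^*=\sum_{[v]}g^*_{u,v}\,Q^\bM_{wF}(v)^*$.
\item[(ii)] We have $\cD_\bG Q^\bG_{wF}=\sgn_\bG\sgn_{Z^0_{\bL_w}}Q^\bG_{wF}$.
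Hence $\cD_\bM\circ\sR^\bG_\bM=\sgn_\bG\sgn_\bM\,\sR^\bG_\bM\circ\cD_\bG$ on
$\Cuni(\GF)$.
\end{enumerate}
\end{corollary}
\begin{proof}
The square matrix of values of the generalized Green functions of $\bM$ is a
product of four matrices: the character tables of the cosets $\CW_\bM$, the
diagonal matrix of the $q^{b_\iota}$, the unitriangular matrix ${}^tP$, and
the matrix of the $\CY_\iota(v)$. By \ref{poly} its inverse is polynomial.
Solving \eqref{trans} over $\bbF_{q^n}$ for $g^{(n)}_{u,v}$ gives (i); the
coefficients are rational because all the values are.

By \ref{main}(ii) and the definition of $\cD_\bG$, duality corresponds under
$Q^\bG$ to multiplication by $\eta_\bL\sum_J(-1)^{|J/F|}\Ind_{W_JF}^{\CW}1$,
where $J$ runs over the $F$-stable sets of simple reflections of $W$. By
Solomon's formula this function is $wF\mapsto\eta_\bL\det w$ (compare
\cite[3.17]{DLM3}). As $\sgn_\bL=\sgn_\bG$ and
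$\det w=\sgn_{Z^0_\bL}\sgn_{Z^0_{\bL_w}}$, we get (ii).
\end{proof}

\section{Fourier transforms and Lusztig induction}
In this section we assume that $p$ is good, that $\bG$ has smooth centre and
simply connected derived group, and that its Lie algebra $\fg$ has a
non-degenerate invariant symmetric form $\beta$ defined over $\Fq$. These
conditions pass to rational Levi subgroups. A factor of type $A_{d-1}$ in a
group with a cuspidal pair has $d$ prime to $p$, so they imply that $p$ is
acceptable in the sense of \cite{Le,Ta2}.

Fix a non-trivial additive character $\psi$ of $\Fq$, and a rational Springer
isomorphism $\phi$ from the unipotent variety to the nilpotent cone, as in
\cite[4.6]{Ta2}. Taking fixed points of $Z^0_\bM$, we see that $\phi$
restricts to a Springer isomorphism for $\bM$. For Levi subgroups we always
use $\psi$ and the restrictions of $\phi$ and $\beta$. Over $\bbF_{q^n}$ we
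compose $\psi$ with the trace. Let $N_\bG$ be the number of positive roots.
Define an endomorphism $\Phi_\bG$ of $\Cuni(\GF)$ by
$$(\Phi_\bG h)(u)=\sgn_\bG\,q^{-N_\bG}\sum_yh(y)\,\psi(\beta(\phi(u),\phi(y))),$$
where $u$ and $y$ are unipotent elements of $\GF$. For each rational block
there is a fourth root of unity $\zeta_\CI$ such that
\begin{equation}\label{eigen}
\Phi_\bG Q^\bG_{wF}=\sgn_\bG\,\zeta_\CI\det(w)\,q^{s/2}\,Q^\bG_{wF}.
\end{equation}
This is \cite[7.2]{US}, in the form for non-split groups given in the proof of
\cite[6.1]{DLM3}. For acceptable primes see \cite[Chapters 5--6]{Le} and
\cite[\S\S10--11]{Ta2}. We shall use only that $Q^\bG_{wF}$ is an eigenvector
and that its eigenvalue has fourth power $q^{2s}$.

\begin{proposition}\label{fourier}
The eigenvalue of $\Phi_\bG$ on $Q^\bG_{wF}$ equals that of $\Phi_{\bL_w}$ on
$f_w$. Consequently $\Phi_\bG\circ R^\bG_\bM=R^\bG_\bM\circ\Phi_\bM$ on
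$\Cuni(\MF)$, for every rational Levi subgroup $\bM$.
\end{proposition}
\begin{proof}
The second assertion follows from the first and \eqref{trans}. Write
$Q=Q^\bG_{wF}$, and call the two eigenvalues $\lambda$ and $\lambda_0$. We use
induction on $\dim\bG$, for all $q$ at once, and may assume $\bL_w\ne\bG$.

Let $n$ be a large admissible prime and $u\in\GF$. In the sum defining
$(\Phi_\bG Q)^{(n)}(u)$ the terms for $y$ and $F(y)$ are equal, since these
elements are conjugate in $\bG^{F^n}$ by \ref{poly}. The orbits of $F$ have
length $1$ or $n$, and the trace from $\bbF_{q^n}$ is the identity on $\Fq$
because $n\equiv1\pmod p$. Hence
$(\Phi_\bG Q)^{(n)}(u)\equiv(\Phi_\bG Q)(u)\pmod n$. Choosing $u$ with
$Q(u)\neq0$ we get $\lambda^{(n)}\equiv\lambda$, and in the same way
$\lambda_0^{(n)}\equiv\lambda_0$. It is thus enough to prove
$\lambda^{(n)}=\lambda_0^{(n)}$ for all large admissible primes $n$.

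Let $\mathbf S\ne1$ be the identity component of the intersection of
$Z_{\bL_w}$ with the derived group of $\bG$. The order of $\mathbf S^{F^n}$ is
a product of values of cyclotomic polynomials at $q^n$. By Zsigmondy's theorem
it has a prime divisor $r>n$. Let $t\in\mathbf S^{F^n}$ have order $r$. As $r$
is large, $\bM=C^0_\bG(t)$ is a proper $F^n$-stable Levi subgroup containing
$\bL_w$. Moreover $r$ divides neither $2p|W|$ nor the order of any group
$A(v)$ in any Levi subgroup. We now write $F$ and $q$ for $F^n$ and $q^n$. Let
$\CO$ be the localization of $\Zbar$ at a prime above $r$. The congruences in
the rest of the proof are modulo its maximal ideal, between functions on the
unipotent elements of $\MF$.

The Steinberg character takes the values $q^{N_\bG}$ at $1$ and
$\sgn_\bG\sgn_\bM q^{N_\bM}$ at $t$, so these numbers are congruent. For
$v\in\MF$, the terms of the sum defining $(\Phi_\bG Q)(v)$ are invariant under
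conjugation of $y$ by $t$, and the unipotent elements fixed by $t$ are those
of $\bM$. Therefore
\begin{equation}\label{c1}
\lambda\,Q|_\MF\equiv\Phi_\bM(Q|_\MF).
\end{equation}

Extend $f_w$ to a function $\tilde f$ on $\bL_w^F$ by $\tilde f(zv)=f_w(v)$
for $z\in Z^{0F}_{\bL_w}$ and $v$ unipotent, and by $0$ elsewhere. Its scalar
product with an irreducible character $\rho$ is either $0$ or
$$\sum_{[v]}f_w(v)\,\overline{\rho(v)}\;[C_{\bL_w}(v)^F:Z^{0F}_{\bL_w}]\inv.$$
For $v$ in the support of a cuspidal pair, $C^0_{\bL_w}(v)/Z^0_{\bL_w}$ is
unipotent \cite[2.8]{ICC}, so the indices are prime to $r$. Thus $\tilde f$ is
an $\CO$-linear combination of characters, and so are
$h=R^\bG_{\bL_w}\tilde f$ and $\sR^\bG_\bM h$. For unipotent $v\in\MF$ it
follows that
$$h(v)\equiv h(tv)=(\sR^\bG_\bM h)(tv)\equiv(\sR^\bG_\bM h)(v),$$
where the equality is the character formula. By \ref{main}(i), $h$ agrees with
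$Q$ on unipotent elements. So $Q|_\MF\equiv\sR^\bG_\bM Q$.

By \ref{main}(ii), $\sR^\bG_\bM Q$ is the sum of the $Q^\bM_{w'F}$, with
coefficients dividing $|W|$, where $w'F$ runs over the classes of $\CW_\bM$
contained in the class of $wF$. This sum is not empty, as $\bL_w\subset\bM$.
Each $(\bL_{w'},f_{w'})$ is $\GF$-conjugate to $(\bL_w,f_w)$, so by induction
$\Phi_\bM$ multiplies each term by $\lambda_0$. Now \eqref{c1} gives
$$(\lambda-\lambda_0)\,\sR^\bG_\bM Q\equiv0.$$
The four matrices in the proof of \ref{gpoly} are invertible over $\CO$, the
first and last by the orthogonality relations. So the generalized Green
functions of $\bM$ remain linearly independent modulo the maximal ideal, and
$\sR^\bG_\bM Q\not\equiv0$. Hence $\lambda\equiv\lambda_0$. Both are units,
their ratio is a fourth root of unity, and $r$ is odd. Therefore
$\lambda=\lambda_0$.
\end{proof}

\begin{remark}\label{zeta}
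In \cite[6.3]{DLM3} one finds the constant
$\tilde\zeta_\CI=(-1)^s\eta_\bL\zeta_\CI$. Take $\bL_w$ to be a Levi
complement of a rational parabolic subgroup of $\bM$. Then \eqref{eigen} and
\ref{fourier} give $\sgn_\bG\zeta_\CI\det w=\sgn_\bM\zeta_{\CI_\bM}$, which
says that $\tilde\zeta_\CI=\tilde\zeta_{\CI_\bM}$. This answers the question
in \cite[6.12]{DLM3}.
\end{remark}

\section{Generalized Gelfand-Graev characters: integrality and restriction}
Now let $\bG$ be arbitrary and $p$ good. Let $\bG_1$ be the simply connected
cover of the derived group of $\bG$. Form $\bG_2\supset\bG_1$ by replacing
each factor $\SL_k$ by
$$\{(g,t)\in\GL_k\times\GL_1\mid\det g=t^{k'}\},$$
where $k'$ is the part of $k$ prime to $p$. This group has smooth centre and
Lie algebra $\mathfrak{gl}_k$. As an abstract group it is the direct product
of $\SL_k$ and its connected centre. The graph automorphism of $\SL_k$ extends
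to it, inverting $t$ and preserving the trace form. So $F$ extends to $\bG_2$,
and $\bG_2$ satisfies the assumptions of \S4. We fix $\psi$, $\phi$ and
$\beta$ for $\bG_2$, and now write $\fg$ for its Lie algebra. The maps
$\bG\leftarrow\bG_1\to\bG_2$ identify the unipotent elements of the three
groups and match their rational Levi subgroups. Each generalized Green
function of $\bG$ thereby becomes one of $\bG_2$ (see \cite[10.1]{ICC}).

Let $u\in\GF$ be unipotent and $e=\phi(u)$. Choose a rational cocharacter
$\mu$ associated with $e$, with grading $\fg=\bigoplus\fg_i$. Then
(\cite[\S5]{Ja}, \cite[\S3]{Ta2})
$$e\in\fg_2,\qquad[\fg_{\ge0},e]=\fg_{\ge2},\qquad
\dim\fg_{\ge2}+\tfrac12\dim\fg_1=N_\bG-b_u.$$
Let $\bU_u$ be generated by the root subgroups of weight $\le-2$. Being
$\mu$-equivariant, $\phi$ maps $\bU_u$ onto $\fg_{\le-2}$ and is a
homomorphism modulo $\fg_{\le-3}$. So $\psi_u(x)=\psi(\beta(e,\phi(x)))$ is a
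linear character of $\bU_u^F$. The generalized Gelfand-Graev character is
$$\Gamma^\bG_u=q^{-\dim\fg_1/2}\Ind_{\bU_u^F}^\GF\psi_u.$$
It is a character, and depends only on the $\GF$-class of $u$ (\cite{Ka2},
\cite[\S5]{Ta2}). Other conventions in the literature differ by a permutation
of the rational classes in each geometric class. We define $\Gamma^\bM_v$ in
the same way, from the Levi subgroup of $\bG_2$ matching $\bM$ and the
restricted data.

The next formula is a form of \cite[7.5]{US}, and we follow Lusztig's method.
We include the proof because we need to know that the constant $\lambda$ does
not depend on $\bM$.

\begin{proposition}\label{formula}
To each $(\bL_w,f_w)$ is attached a scalar $\lambda$, with $|\lambda|^2=q^s$,
such that for every rational Levi subgroup $\bM\supset\bL_w$, including $\bG$,
and every unipotent $u\in\MF$,
\begin{equation}\label{QGamma}
\lambda\,\scal{Q^\bM_{wF}}{\Gamma^\bM_u}=\sgn_\bM\,q^{b_u}\,Q^\bM_{wF}(u)^*.
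\end{equation}
\end{proposition}
\begin{proof}
The scalar product can be computed in $\bU_u^F$, and passing to $\bG_2$
changes $\sgn_\bM$ by a sign independent of $\bM$. So we may assume
$\bG=\bG_2$. Let $\lambda$ be the eigenvalue in \ref{fourier}. It is enough to
show, for any group $\bG$ as in \S4 and any rational pair $\iota$, that
\begin{equation}\label{XGamma}
\scal{\Phi_\bG\tX_\iota}{\Gamma_u}=\sgn_\bG\,q^{b_u}\,\tX_\iota(u)^*.
\end{equation}
Transport $\CX_\iota$ and $K=\IC(\overline C_\iota,\CE_\iota)$ to $\fg$ by
$\phi$, extending by zero. Put $\Sigma=e+\fg_{\le1}$, which has codimension
$c=\dim\fg_{\ge2}$. The orthogonal of $\fg_{\le-2}$ is $\fg_{\le1}$, so
Frobenius reciprocity gives
$$\scal{\Phi_\bG\tX_\iota}{\Gamma_u}=\sgn_\bG\,q^{b_\iota-N_\bG-\dim\fg_1/2}
\sum_{y\in\Sigma^F}\CX_\iota(y).$$

The action $t\cdot y=t^2\Ad(\mu(t)\inv)y$ of the multiplicative group
contracts $\Sigma$ to $e$. The conjugation map $\bG\times\Sigma\to\fg$ is
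smooth at $(1,e)$, and hence everywhere. So the Verdier dual of $K|_\Sigma$ is
$K^\vee|_\Sigma[2d](d)$, where $K^\vee=\IC(\overline C_\iota,\CE_\iota^\vee)$
and $d=\dim C_\iota-c$. Equivariant local systems on nilpotent orbits are also
equivariant for scaling by $t^2$, as one sees from the associated
cocharacters. Thus $K^\vee|_\Sigma$ is equivariant for the contraction, and
its cohomology is its stalk at $e$. The trace formula and duality give
$$\sum_{y\in\Sigma^F}\CX_\iota(y)=q^{d}\,\Tr(F\inv\mid K_e^\vee).$$

The stalk $K_e^\vee$ is pure \cite[24.6]{CS}. With \ref{poly}, applied to a
suitable power of $F$, this shows that the eigenvalues of $F$ on it have the
form $\omega_jq^{a_j}$, with $\omega_j$ a root of unity and $a_j\in\bbZ$. We
may assume $\omega_j^m=1$. By \ref{facts}(i) we then have
$\CX^{(n)}_\iota(u)=\sum_j\pm\omega_j\inv q^{na_j}$ for admissible $n$, the
signs being given by the cohomological degrees. Hence
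$\Tr(F\inv\mid K^\vee_e)=\CX_\iota(u)^*$. Since $\dim C_\iota=2N_\bG-2b_\iota$
and $c+\frac12\dim\fg_1=N_\bG-b_u$, the total power of $q$ is
$q^{b_u-b_\iota}$, and \eqref{XGamma} follows.
\end{proof}

We deduce that the orthogonality relation \cite[6.8]{DLM3} holds for all $q$.

\begin{corollary}\label{orth}
The scalar product $\scal{\Gamma_u}{\cD_\bG\Gamma_{u'}}$ is zero unless $u$
and $u'$ are $\GF$-conjugate, in which case it is
$\pm|A(u)^F|\,|C^0_\bG(u)^F|_{p'}$.
\end{corollary}
\begin{proof}
Let $Q$ run over the orthogonal basis of generalized Green functions, and put
$\nu_Q=\scal QQ\inv$. For $Q=Q_{wF}$ we have $\nu_Q=\CZ(wF)/|C_W(wF)|$. For a
connected group $\bH$ the order formula gives
$|\bH^F|^*=\sgn_\bH q^{-\dim\bH}|\bH^F|_{p'}$ \cite[3.10]{DLM3}, so that
$\nu_Q^*=\sgn_{Z^0_{\bL_w}}q^{-\rk\bG-s}\nu_Q$. By \eqref{QGamma} and
\ref{gpoly}(ii),
$$\scal{\Gamma_u}{\cD_\bG\Gamma_{u'}}
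=\sum_Q\nu_Q\scal{\Gamma_u}Q\scal{\cD_\bG Q}{\Gamma_{u'}}
=\sgn_\bG\,q^{b_u+b_{u'}+\rk\bG}\Bigl(\sum_Q\nu_Q\overline{Q(u)}Q(u')\Bigr)^*.$$
As the $Q$ form an orthogonal basis, the last sum is $|C_\GF(u)|$ if $u$ and
$u'$ are conjugate, and $0$ otherwise. Now use $2b_u+\rk\bG=\dim C_\bG(u)$ and
the order formula for $C^0_\bG(u)$.
\end{proof}

Let $\Lambda(\GF)$ be the group of unipotently supported virtual characters,
and put $\CA=\Zbar[1/p]$. The following lemma holds for all $p$.

\begin{lemma}\label{divis}
Let $x,y\in\Lambda(\GF)$. Then $x(u)\in|C_\GF(u)|\,\CA$ for every unipotent
$u$, and the integer $\scal xy$ is divisible by $|Z_\bG^F|$.
\end{lemma}
\begin{proof}
Let $S$ be a Sylow subgroup of $C_\GF(u)$ for a prime other than $p$. Then
$x(u)/|S|=|S|\inv\sum_{t\in S}x(tu)$ is the trace of $u$ on the $S$-invariants
of $x$, and so is an algebraic integer. This gives the first assertion. It
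follows that $\scal xy=\sum_{[u]}x(u)\overline{y(u)}/|C_\GF(u)|$ lies in
$|Z^F_\bG|\,\CA$, and $|Z_\bG^F|$ is prime to $p$.
\end{proof}

\begin{theorem}\label{kawanaka}
Let $p$ be good and $q$ arbitrary. As $u$ runs over the unipotent classes of
$\GF$, the $\Gamma_u$ form a $\bbZ$-basis of $\Lambda(\GF)$.
\end{theorem}
\begin{proof}
Put $c_u=|C_\GF(u)|$, and let $\pi_u$ be $c_u$ times the characteristic
function of the class of $u$, so that $\scal{\pi_u}{\pi_u}=c_u$. By
\ref{divis}, $\Lambda(\GF)\subset\bigoplus_u\CA\pi_u$. Let $B$ and $B'$ be the
matrices over $\CA$ which express the $\Gamma_u$ and the $\cD_\bG\Gamma_u$ in
terms of the $\pi_u$. In good characteristic $|A(u)|$ is prime to $p$
\cite[III, \S3]{SS}, so \ref{orth} reads
$$B\,\diag(c_u)\;{}^t\overline{B'}=\diag(\pm(c_u)_{p'}).$$
Taking determinants, we see that $\det B$ is a unit of $\CA$. Hence every
$x\in\Lambda(\GF)$ can be written $\sum_ua_u\Gamma_u$ with $a_u\in\CA$. But
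\ref{orth} also gives $a_u=\pm\scal x{\cD_\bG\Gamma_u}/(c_u)_{p'}$, a rational
number with denominator prime to $p$. So $a_u\in\bbZ$.
\end{proof}

\begin{theorem}\label{restriction}
Let $p$ be good and $q$ arbitrary. For every rational Levi subgroup $\bM$ and
every unipotent $u\in\GF$,
$$\sR^\bG_\bM\Gamma^\bG_u=\sgn_\bG\sgn_\bM\sum_{[v]}q^{b_u-b_v}g^*_{u,v}\,
\Gamma^\bM_v,$$
and the coefficients $q^{b_u-b_v}g^*_{u,v}$ are integers.
\end{theorem}
\begin{proof}
Let $Q^\bM_{wF}$ be any generalized Green function of $\bM$. Using in turn
\eqref{trans}, \eqref{QGamma} for $\bG$, \ref{gpoly}(i), and \eqref{QGamma}
for $\bM$, we find
\begin{align*}
\scal{Q^\bM_{wF}}{\sR^\bG_\bM\Gamma^\bG_u}
&=\scal{Q^\bG_{wF}}{\Gamma^\bG_u}
=\lambda\inv\sgn_\bG\,q^{b_u}\sum_{[v]}g^*_{u,v}\,Q^\bM_{wF}(v)^*\\
&=\sgn_\bG\sgn_\bM\sum_{[v]}q^{b_u-b_v}g^*_{u,v}\,
\scal{Q^\bM_{wF}}{\Gamma^\bM_v}.
\end{align*}
The $g^*_{u,v}$ are rational and the $Q^\bM_{wF}$ span $\Cuni(\MF)$, so the
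formula follows. The coefficients are integers by \ref{kawanaka} for $\bM$.
\end{proof}

For example, let $\bG=\GL_3$, let $\bM=\GL_2\times\GL_1$ be split, and let $u$
be subregular. The classes $(2)$ and $(1,1)$ of $\GL_2$ give $g_{u,v}=q$ and
$1$, with $b_u-b_v=1$ and $0$. Thus
$\sR^\bG_\bM\Gamma_u=\Gamma_{(2)}+\Gamma_{(1,1)}$.

When $p$ is bad, one can choose scalars $\lambda$ with $|\lambda|^2=q^s$,
depending only on the block and on the class of $wF$, and take \eqref{QGamma}
as the definition of class functions $\Gamma_u$. The proofs of \ref{orth} and
of the formula in \ref{restriction} then apply unchanged. Theorem
\ref{kawanaka}, however, does not extend.

\begin{proposition}\label{bad}
If $p$ is bad for $\bG$, there is no choice of the scalars $\lambda$ for which
these functions form a $\bbZ$-basis of $\Lambda(\GF)$.
\end{proposition}
\begin{proof}
By Brauer's characterization of characters, $|\GF|_{p'}$ times the
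characteristic function of the unipotent set is a virtual character. So
$\Lambda(\GF)\otimes\bbZ_{(p)}$ is an orthogonal direct summand of
$\bbZ_{(p)}\Irr(\GF)$, and the discriminant of $\Lambda(\GF)$ is prime to $p$.
If the $\Gamma_u$ were a basis, the $\cD_\bG\Gamma_u$ would be another, and by
\ref{orth} every $|A(u)^F|$ would divide this discriminant. But in bad
characteristic a regular unipotent $u$ does not lie in $C^0_\bG(u)$
\cite[III, 1.14]{SS}, so that $p$ divides $|A(u)^F|$.
\end{proof}

\section{Application to the regular case}
In this section $p$ and $q$ are arbitrary. Let $\bT\bU$ be a rational Borel
subgroup, with $\bT$ a rational maximal torus. Modulo the non-simple root
subgroups, $\bU^F$ is a product of additive groups of finite fields, indexed
by the $F$-orbits $\omega$ of simple roots. A character
$\chi=\prod_\omega\chi_\omega$ of this quotient is regular if every
$\chi_\omega$ is non-trivial, and then $\Gamma_\chi=\Ind_{\bU^F}^\GF\chi$ is a
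Gelfand-Graev character. Conjugation by the elements $y\in\bG$ with
$y\inv F(y)\in Z_\bG$ gives an action of $H_\bG=H^1(F,Z_\bG)$ on class
functions. This group has order $|Z_\bG^F|/|Z_\bG^{0F}|$, and it permutes the
$\bT^F$-orbits of regular characters simply transitively
\cite[Chapter 14]{DM}.

The Harish-Chandra restriction of $\Gamma_\chi$ to a standard Levi subgroup is
the Gelfand-Graev character defined by restricting $\chi$ \cite[\S2]{DLM1}.
Hence
$$\Xi_\chi:=\cD_\bG\Gamma_\chi=\Ind_{\bU^F}^\GF\prod_\omega(1-\chi_\omega).$$
This function lies in the space $\Creg(\GF)$ of class functions supported on
regular unipotent elements. Such an element lies in only one Borel subgroup,
so $\Xi_\chi(x)=\sum_{t\in\bT^F}\prod_\omega(1-\chi_\omega(txt\inv))$ for
$x\in\bU^F$. Define a Hermitian form on $\Creg(\GF)$ by
$$[x,y]_\bG=\eta_\bG\,|Z^{0F}_\bG|\inv\scal x{\cD_\bG y}.$$
From the two expressions for $\Xi_\chi$ we read off that
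\begin{equation}\label{Xi}
\scal{\Xi_\chi}1=1,\qquad
[\Xi_\chi,\Xi_{\chi'}]_\bG=\begin{cases}|H_\bG|&\text{if $\chi$ and $\chi'$ are
$\bT^F$-conjugate,}\\0&\text{otherwise,}\end{cases}
\end{equation}
and that $\sum_\chi\Xi_\chi$ is constant on the regular unipotent elements.

Call a block regular if $C_{\iota_0}$ is the regular class of $\bL$. For a
rational regular block put $E^\bG_\CI=Q^\bG(\CZ)$. We write $E_0^\bG$ in the
case of the principal block, where $\bL$ is a torus and we take $f_1(1)=1$.

\begin{lemma}\label{contract}
The $E^\bG_\CI$ form an orthogonal basis of $\Creg(\GF)$ for $[\ ,\ ]_\bG$,
and $[E^\bG_\CI,E^\bG_\CI]_\bG=q^s$. In particular the form is positive
definite. The map $\sR^\bG_\bM$ takes $\Creg(\GF)$ to $\Creg(\MF)$ and does
not increase norms.
\end{lemma}
\begin{proof}
By \ref{facts}(iii), $\scal{E_\CI}{\tX_\iota}=\scal1{\tphi_\iota}_\CW$ for
$\iota\in\CI^F$. So by \ref{facts}(iv), $E_\CI$ is orthogonal to all the
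$\CX_\iota$ with non-regular support. These span the unipotently supported
functions which vanish on the regular class, so $E_\CI\in\Creg(\GF)$. The
$E_\CI$ form a basis, as there is one for each rational pair with regular
support. They are orthogonal because $\cD_\bG$ preserves blocks.

A rational torus $\mathbf S$ satisfies
$\sgn_{\mathbf S}|\mathbf S^F|=\det(1-F\mid Y(\mathbf S))$. Hence by
\ref{gpoly}(ii),
$$\scal{E_\CI}{\cD_\bG E_\CI}=\frac{\sgn_\bG\,q^s}{|W|}\sum_{w\in W}
\det(1-wF\mid Y(Z^0_\bL))=\sgn_\bG\,q^s\det(1-F\mid Y(Z^0_\bG)),$$
since the positive exterior powers of the reflection representation have no
invariants. The right side is $\eta_\bG q^s|Z_\bG^{0F}|$. Finally,
\ref{main}(ii) shows that $\sR^\bG_\bM E^\bG_\CI$ is $E^\bM_{\CI_\bM}$ or $0$.
\end{proof}

\begin{theorem}\label{regular}
For all $p$ and $q$, every rational Levi subgroup $\bM$ and every
Gelfand-Graev character $\Gamma$ of $\GF$, the function
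$\sgn_\bG\sgn_\bM\,\sR^\bG_\bM\Gamma$ is a Gelfand-Graev character of $\MF$.
\end{theorem}
\begin{proof}
Put $\Xi=\cD_\bG\Gamma$ and $x=\sR^\bG_\bM\Xi$. Let $\Xi_1,\dots,\Xi_h$, where
$h=|H_\bM|$, be the duals of the Gelfand-Graev characters of $\MF$. By
\ref{gpoly}(ii) we must show that $x$ is one of the $\Xi_i$.

Since $Z_\bM=Z_\bG Z^0_\bM$, the map $H_\bG\to H_\bM$ is onto. Its kernel acts
through conjugation by elements of $Z_\bM$. These normalize $\bV$ and
centralize $\bM$, so they do not change $\sR^\bG_\bM\Xi$. Thus $x$ is also the
Lusztig restriction of the average of $\Xi$ over this kernel. By \eqref{Xi}
that average has square norm $h$, so $[x,x]_\bM\le h$ by \ref{contract}.

The numbers $n_i=[x,\Xi_i]_\bM/h=\eta_\bM\scal x{\cD_\bM\Xi_i}/|Z^F_\bM|$ are
integers by \ref{divis}. To find their sum, note that the function $Q^\bG(1)$
of the principal block equals $1$ on the regular class. So the coefficient of
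$E^\bG_0$ in $\Xi$ is $\scal\Xi1=1$. It follows that $x$, like each $\Xi_i$,
has component $E_0^\bM$ in the principal block. Now $\sum_i\Xi_i$ lies in the
principal block, being constant on the regular class. Hence
$$\sum_in_i=h\inv\Bigl[\Xi_1,\sum_i\Xi_i\Bigr]_\bM=1,$$
and some $n_i$ is at least $1$. For this $i$ we have
$[x-\Xi_i,x-\Xi_i]_\bM\le h-2n_ih+h\le0$, so $x=\Xi_i$.
\end{proof}

Finally let $\CO$ be the ring of integers of a sufficiently large finite
extension of $\bbQ_\ell$. Let $e_\chi\in\CO\bU^F$ be the idempotent of a
regular character. The Gelfand-Graev module $\CO\GF e_\chi$ is projective,
with character $\Gamma_\chi$. Put $k=\overline\bbF_\ell$. By a {\it standard
complex} of $\bG$ we mean $\RG(\bX_{\bV'},k)[\dim\bX_{\bV'}]$, where $\bV'$ is
the unipotent radical of a Borel subgroup containing a rational maximal torus.
We use two results.
\begin{enumerate}
\item[(a)] If $C$ is a standard complex, then $e_\chi C$ has cohomology only
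in degree $0$. This is contained in the main theorem of \cite{Du}.
\item[(b)] There is a family of projective $k\GF$-modules, placed in degree
$0$, which generates the derived category and whose members are iterated
extensions of direct summands of standard complexes. These are the tilting
representations of Eteve \cite[\S1.2]{Et}, found independently by Zhu.
\end{enumerate}

\begin{theorem}\label{derived}
For all $p$ and $q$, all $\ell\ne p$, and every parabolic subgroup $\bM\bV$
with $\bM$ rational, there is a regular character $\chi'$ for $\bM$ such that
$$\RHom_{\CO\GF}\bigl(\RG(\bX_\bV,\CO),\CO\GF e_\chi\bigr)\simeq
\CO\MF e_{\chi'}[\dim\bX_\bV].$$
\end{theorem}
\begin{proof}
Put $d=\dim\bX_\bV$ and $D=e_\chi\RG(\bX_\bV,\CO)[d]$. As $\MF$ acts freely on
$\bX_\bV$, this is a perfect complex of right $\CO\MF$-modules. Let
$D_k=D\otimes^{\mathrm L}_\CO k$. Let $C$ be a standard complex of $\bM$,
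defined by $\bV'\subset\bM$. The transitivity isomorphism
$\bX_\bV\times_\MF\bX_{\bV'}\simeq\bX_{\bV\bV'}$ shows that
$D_k\otimes^{\mathrm L}_{k\MF}C\simeq e_\chi C'$ for a standard complex $C'$
of $\bG$. By (a) this lies in degree $0$.

The class of complexes $C$ for which $D_k\otimes^{\mathrm L}_{k\MF}C$ lies in
degree $0$ is closed under extensions and direct summands. By (b) for $\bM$ it
contains every indecomposable projective module, and hence $k\MF$. So $D_k$
lies in degree $0$. It is then a module of finite projective dimension over a
group algebra, and therefore projective. A minimal complex of projectives
representing $D$ remains minimal over $k$, so $D$ too is a projective module
in degree $0$.

The left side of the statement is $\mathrm{Hom}_\CO(D,\CO)[d]$, and its
character is $\sR^\bG_\bM\Gamma_\chi$. By \ref{regular}, the projective module
$\mathrm{Hom}_\CO(D,\CO)$ has the character of a Gelfand-Graev module.
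Projective $\CO\MF$-modules are determined by their characters, so the two
modules are isomorphic.
\end{proof}

\end{document}
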